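\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{assu}[remark]{Assumption}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pp}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\wt}{\widetilde}
\numberwithin{equation}{section}

\title{Surfaces with $K^2<4\chi$ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Reid's two conjectures on minimal surfaces of general type with $K^2<4\chi$ in every characteristic $p>0$. If $K^2\leq \frac{4g}{g+1}p_g-b$, where $b$ depends only on $g$ and $p$, then the surface has a fibration of genus at most $g$. If $K^2<4\chi$, then the \'etale fundamental group is finite or has an open subgroup which is the fundamental group of a curve.
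\medskip

\noindent\textbf{Keywords:} Surfaces of general type, canonical map, pencils of small genus, fundamental group, positive characteristic.
\medskip

\noindent{\em 2020 Mathematics Subject Classification:} 14J29, 14G17, 14F35
\end{abstract}
\maketitle

\section{Introduction}

Minimal surfaces of general type close to the Noether line carry pencils of curves of small genus. Reid \cite{re} conjectured that this behaviour persists up to the line $K^2=4\chi$, in two senses. First, there should be constants $a_g,b_g$, with $a_g$ increasing to $4$, such that $K^2\leq a_g\chi-b_g$ forces a pencil of genus at most $g$. Secondly, if $K^2<4\chi$, the algebraic fundamental group should be finite or commensurable with that of a curve.

Over the complex numbers, the range $K^2\leq 3\chi$ was studied by Horikawa \cite{ho}, Reid \cite{re}, and Mendes Lopes and Pardini \cite{mp}. Xiao treated hyperelliptic surfaces and fibrations of low slope (\cite{x1}, \cite{x2}). Pardini \cite{pa} proved the Severi inequality $K^2\geq4\chi$ for surfaces of maximal Albanese dimension, which is a consequence of the second conjecture.

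In positive characteristic, Liedtke \cite{li} proved Noether's inequality and studied the surfaces attaining it. Yuan and Zhang \cite{yz} extended the Severi inequality, and bounded $p_g$ when a fibration is already given. In this paper we prove both conjectures in every characteristic $p>0$. For a minimal surface $S$ of general type the results are as follows.

\begin{itemize}
\item {\it Theorem \ref{pencil}}: For each $g\geq2$ there is a constant $b=b(g,p)$ such that, if
$$K_S^2\leq \frac{4g}{g+1}\,p_g(S)-b,$$
then $S$ has a fibration of genus at most $g$.
\item {\it Theorem \ref{group}}: If $K_S^2<4\chi(\OO_S)$ and $\pi_1(S)$ is infinite, then some finite \'etale cover $Y$ of $S$ has a fibration $Y\to B$ inducing an isomorphism $\pi_1(Y)\cong\pi_1(B)$.
\end{itemize}

Since $\chi\leq p_g+1$, the first statement also holds with $\chi$ in place of $p_g$. The second concerns the whole \'etale fundamental group, including covers of degree divisible by $p$. No separability, smoothness of fibres or liftability is assumed. The constants depend on $p$, and we make no assertion in characteristic zero.

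The proof does not use uniform position, Bogomolov's inequality or generic smoothness. Following Reid's suggestion to look at the quadrics through the canonical image, we study relations $a_1v_1+\dots+a_5v_5=0$ between canonical forms. If $K^2<4p_g$ there are many of them. When $S$ has no pencil of small genus, we deduce from the Cayley--Bacharach property that a large family of such relations holds on a non-trivial double structure on $S$. Counting dimensions over the fields $k(S)^{p^e}$ then shows that this is impossible.

Section 2 contains two elementary lemmas. In Section 3 we make a first division into cases and choose an extremal subsystem of $|K_S|$. The double structure is constructed in Section 4 and excluded in Section 5. The two theorems are deduced in Section 6.

\medskip
\noindent{\it Notation.} The ground field $k$ is algebraically closed of characteristic $p>0$. Throughout, $S$ is a smooth minimal surface of general type, $K=K_S$, $r=p_g(S)$ and $E=k(S)$. We write $\pi_1$ for the \'etale fundamental group. A {\em fibration} is a morphism $f:S\to B$ onto a smooth curve with $f_*\OO_S=\OO_B$. Its general fibre $F$ is integral (\cite{ba}, Corollary 7.3), and its {\em genus} is $p_a(F)$.

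Dividing by a fixed canonical form, we regard $H^0(K)$ as a subspace of $E$. A subspace $V$ is {\em birational} if the ratios of its elements generate $E$. By general projection, five general elements of $V$ then span a birational subspace. The elements vanishing on a finite set $Y$ form $V(-Y)$. For subspaces of a commutative algebra, $AB$ is the span of the products and $V^2=VV$. For $q$ a power of $p$, however, $E^q$ is the field of $q$-th powers, and $\mm^{[q]}$ is the ideal generated by the $q$-th powers of the elements of an ideal $\mm$.

\section{Products of linear systems}

Let $V$ be a finite dimensional subspace of a commutative algebra over an infinite field. Set
$$\sigma(V)=5\dim V-\dim V^2 .$$
For $a=(a_1,\dots,a_5)\in V^{\oplus5}$ we write $P$ for the span of the $a_i$. A {\em relation of $a$ in $V$} is an element $v\in V^{\oplus 5}$ with $\sum a_iv_i=0$. The relations form a space of dimension $5\dim V-\dim PV$.

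The first lemma rests on a standard remark about spaces of matrices of bounded rank (cf.\ \cite{fl}).

\begin{lem}\label{rank}
Suppose that $a$ maximizes $\dim PV$, and let $\kappa$ be the dimension of its space of relations. Then there is a subspace $P\subset A\subset V$ with $AV\subset PV$ and $\sigma(A)=\kappa$.
\end{lem}
\begin{proof}
If $v$ is a relation of $a$ and $w\in V^{\oplus5}$, then $\sum w_iv_i\in PV$. Otherwise $a+tw$ would give a product of larger dimension for general $t$. So
$$V_1=\{f\in V: fV\subset PV\}$$
contains $P$ and all entries of all relations. If $V_1=V$, then $PV=V^2$ and we take $A=V$.

Otherwise let $a'\in V_1^{\oplus5}$ be general, with span $P'$. Then $P'V\subset PV$, with equality by semicontinuity. By the first paragraph applied to $a'$, all relations of $a'$ in $V$ have entries in $V_1$. So $a$ and $a'$ both have a $\kappa$-dimensional space of relations in $V_1$. Hence $a$ maximizes $\dim PV_1$, and we conclude by induction on $\dim V$.
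\end{proof}

The second lemma is Freiman's count by rows \cite{fr}. We write $n\Gamma$ for the $n$-fold sumset.

\begin{lem}\label{rows}
Let $\mu\geq 0$ be an integer and $\Gamma\subset\Z^2\cap[0,\mu]^2$. Then
$$|2\Gamma|\geq4|\Gamma|-4(\mu+1),\qquad |2^j\Gamma|\geq4^j(|\Gamma|-2\mu-2)\quad(j\geq0).$$
\end{lem}
\begin{proof}
Let the non-empty rows have $n_1,\dots,n_h$ elements, in order of height. Adding each row to itself and to the next one gives
$$|2\Gamma|\geq\sum_{i\leq h}(2n_i-1)+\sum_{i<h}(n_i+n_{i+1}-1)=4|\Gamma|-n_1-n_h-2h+1 .$$
This proves the first inequality. The second follows by iteration, because $\sum_{j\geq 0}(2^j\mu+1)4^{-j}\leq2\mu+2$.
\end{proof}

We use this lemma as in the theory of Okounkov bodies \cite{lm}. Fix local parameters at $z\in S$, and order monomials by degree and then lexicographically. For a finite dimensional $A\subset\OO_{S,z}$, let $\Gamma(A)$ be the set of exponents of the lowest monomials of its non-zero elements. Then $|\Gamma(A)|=\dim A$ and $\Gamma(A)+\Gamma(B)\subset\Gamma(AB)$.

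\section{The canonical map}

We recall two facts valid in every characteristic. One is Noether's inequality $K^2\geq2r-4$ \cite{li}. The other is Ekedahl's bound $h^1(2K)\leq1$ \cite{ek}, which gives
\begin{equation}\label{p2}
h^0(2K)\leq K^2+r+2 .
\end{equation}

Fix $0<\varepsilon\leq1$ and put
$$\theta=\varepsilon/2,\qquad \delta=\theta/18,\qquad \eta=\theta/200 .$$
Choose powers $q_*$ and $s$ of $p$, and an integer $J$, such that
$$q_*>3p^2/(\theta\delta),\qquad s\geq30/\theta,\qquad(1-\eta)^J<\delta .$$
Finally set $q_j=p^2q_*s^j$ and $m=16q_J^2$. These numbers depend only on $\varepsilon$ and $p$. By ``$r$ is large'' we mean that $r$ exceeds a bound depending only on $\varepsilon$ and $p$.

Our aim, reached in Section 5, is to show that the following is contradictory.

\begin{assu}\label{ass}
$K^2\leq(4-\varepsilon)r$, $r$ is large, and $S$ has no fibration with $KF\leq5m^2$.
\end{assu}

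Put $\mu=\lfloor K^2/m\rfloor$. Under Assumption \ref{ass},
\begin{equation}\label{mu}
2\mu+2\leq r/q_J^2\leq\theta r/900 .
\end{equation}

\begin{lem}\label{mult}
Under Assumption \ref{ass}, there is a dense open subset of $S$ at each point of which all canonical divisors have multiplicity at most $\mu$.
\end{lem}
\begin{proof}
The condition is open, so suppose that it fails at every $z\in S$. A canonical divisor of multiplicity greater than $K^2/m$ at $z$ has a component $C_z$ with $KC_z<m\operatorname{mult}_zC_z$. Every canonical divisor of multiplicity at least $m$ at $z$ contains $C_z$. So $C_z$ imposes at most $m^2$ conditions on $|K|$.

Thus any $\lfloor(r-1)/m^2\rfloor$ distinct curves $C_z$ lie in one canonical divisor, and the sum of their canonical degrees is at most $K^2<4r$. As the curves $C_z$ cover $S$, infinitely many of them satisfy $KC\leq5m^2$.

By the index theorem and adjunction, these curves have $C^2\leq0$ and lie in finitely many numerical classes. So infinitely many are numerically equivalent, and hence pairwise disjoint. Infinitely many pairwise disjoint irreducible curves on a smooth projective surface are contained in fibres of a fibration, in any characteristic \cite{bps}. Almost all of them are then whole fibres, contrary to Assumption \ref{ass}.
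\end{proof}

So at a general point we have $\Gamma(A)\subset[0,\mu]^2$ for all $A\subset H^0(K)$.

\begin{lem}\label{bir}
Under Assumption \ref{ass}, the canonical map is birational.
\end{lem}
\begin{proof}
Otherwise the canonical image is a curve, or a surface of degree at most $K^2/2$. Its Hilbert function is then at most $K^2n^2/4+O(n)$. Lemma \ref{rows} gives $r-2\mu-2\leq K^2/4\leq r-\theta r/2$, which contradicts \eqref{mu}.
\end{proof}

In the spirit of Petridis \cite{pe}, we choose a birational subspace $V\subset H^0(K)$ which maximizes $\sigma(V)-\theta\dim V$ among birational subspaces. From now on $V$ denotes this subspace and $\sigma=\sigma(V)$.

\begin{lem}\label{opt}
Under Assumption \ref{ass}:
\begin{enumerate}
\item $\sigma\geq\theta r-2$;
\item if $A\subset V$ is birational of codimension $c$, then $\sigma(A)\leq\sigma-\theta c$;
\item every subspace of $V$ of codimension $c\leq\theta r/10$ is birational.
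\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{p2}, $\sigma(H^0(K))\geq2\theta r-2$. So (1) and (2) follow from the choice of $V$.

Suppose that $A$ as in (3) is not birational. Rescale $V$ so that $1\in A$. Some $v\in V$ lies outside the field generated by $A$, and therefore $vA\cap A^2=0$. By Lemma \ref{rows},
$$\dim V^2\geq\dim A^2+\dim A\geq5\dim A-4(\mu+1).$$
Hence $\sigma\leq5c+4(\mu+1)$, which contradicts (1) and \eqref{mu}.
\end{proof}

\section{Relations between canonical forms}

We keep Assumption \ref{ass}. Let $z\in S$ be general and $V_0=V(-z)$. Fix $w_0\in V$ with $w_0(z)=1$. For linearly independent $a_1,\dots,a_5\in V_0$ with span $P$, set
$$H(P)=\{h\in P:hw_0\in PV_0\}.$$
Equivalently, $H(P)$ consists of the elements $\sum v_i(z)a_i$, where $v$ is a relation of $a$ in $V$. These are the differentials at $z$ of the quadrics $\sum a_iv_i$.

\begin{lem}\label{cb}
For general $a\in V_0^{\oplus5}$:
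\begin{enumerate}
\item $\dim H(P)=2$;
\item the relations of $a$ in $V_0$ form a space of dimension $\sigma-1$, so that $PV_0$ has codimension $4$ in $V^2$;
\item $\{f\in V_0:fV_0\subset PV_0\}$ has codimension at most $1/\theta$ in $V$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $S'\to S$ resolve the base points of $V$, and let $L$ be the moving part. Then $K_{S'}-L$ is represented by an effective divisor not containing $z$. Since $V$ is birational and $z$ is general, $V_0$ generates $L\otimes\mm_z$. Hence $z$ is the only common zero of the $a_i$, and the scheme $Z=\{a_1=a_2=0\}\subset S'$ is finite and is reduced at $z$.

Take three relations $v^{(1)},v^{(2)},v^{(3)}$ of $a$ in $V$, and put
$$\Delta=\det\big(v^{(j)}_i\big)_{3\leq i\leq5,\ 1\leq j\leq3}\in H^0(3L).$$
By Cramer's rule, $\Delta a_3$, $\Delta a_4$ and $\Delta a_5$ vanish on $Z$. So $\Delta$ vanishes on the scheme $Z\setminus\{z\}$. The complete intersection $Z$ has the Cayley--Bacharach property: a section of $K_{S'}+2L$ vanishing on a subscheme of colength one vanishes on $Z$ (apply \cite{hl}, Theorem 5.1.1, to the Koszul resolution). Therefore $\Delta(z)=0$.

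Every relation satisfies $\sum v_i(z)\,da_i(z)=0$, so $v(z)$ is determined by its last three entries. It follows that $\dim H(P)\leq2$.

Since $PV\subset V^2(-z)$, the relations of $a$ in $V$ have dimension at least $\sigma+1$. So those in $V_0$ have dimension
$$\kappa\geq\sigma+1-\dim H(P)\geq\sigma-1 .$$
Lemma \ref{rank} gives $P\subset A\subset V_0$ with $\sigma(A)=\kappa$ and $AV_0\subset PV_0$. The spaces $V_0$, $P$ and $A$ are birational. By Lemma \ref{opt}(2), $\kappa=\sigma-1$ and $A$ has codimension at most $1/\theta$ in $V$. All the assertions follow.
\end{proof}

Next we show that the spaces $H(P)$ are cut out by one fixed subspace of $V$. For this we need relations with only four terms.

\begin{lem}\label{four}
Let $c_0=\lceil20/\theta^2\rceil$ and $N=\dim V-c_0$. Let $Y=\{z,y_2,\dots,y_N\}$ be general, and let $a_1,\dots,a_4\in V(-Y)$ be general. Then there are $v_1,\dots,v_4\in V$, not all vanishing at $z$, with $\sum a_iv_i=0$.
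\end{lem}
\begin{proof}
The set $Y$ imposes independent conditions on $V$ and on $V^2$. So the solutions $v$ form a space of dimension at least
$$4\dim V-(\dim V^2-N)=\sigma-c_0 .$$
This exceeds $4c_0=\dim V(-Y)^{\oplus4}$, so some solution is non-zero at some point of $Y$. The variety of pairs $(Y,a)$, with $Y$ ordered, is irreducible and is preserved by permutations of $Y$. Hence the same is true at each point of $Y$.
\end{proof}

\begin{lem}\label{linear}
There is a subspace $H_z\subset V$ of codimension $4$ such that $H(P)\subset H_z$ for general $a\in V_0^{\oplus5}$.
\end{lem}
\begin{proof}
The proof has three steps.

\medskip
\textbf{Step 1:} {\it An incidence variety.}

The rule $a\mapsto PV_0$ defines a morphism from a dense open set $\Omega\subset V_0^{\oplus5}$ to the Grassmannian of subspaces of codimension $4$ in $V^2$. Let $\mathcal X$ be the closure of its image, and for $X\in\mathcal X$ put $A_X=\{f\in V_0:fV_0\subset X\}$. Shrinking $\mathcal X$ and $\Omega$, we may assume that $\mathcal X$ is smooth and that $A_X$ has constant codimension $e\leq1/\theta$ in $V_0$. Then
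$$I=\{(X,a):X\in\mathcal X,\ a\in A_X^{\oplus5}\}$$
is a vector bundle over $\mathcal X$. The projection $\pi:I\to V_0^{\oplus5}$ is an isomorphism over $\Omega$, with inverse $a\mapsto(PV_0,a)$. In particular $\dim\mathcal X=5e$.

Differentiating $X\mapsto A_X$, a tangent vector $\xi\in T_X\mathcal X$ gives a linear map $\xi:A_X\to V_0/A_X$. The map $\pi$ is \'etale at $(X,a)$ if and only if no non-zero tangent vector kills all the $a_i$. This condition depends only on the classes of the $a_i$ modulo $B_X=\bigcap_\xi\ker\xi$, which has codimension at most $e+5e^2$ in $V_0$.

\medskip
\textbf{Step 2:} {\it Let $a_1,\dots,a_6\in V_0$ be general, $P=\langle a_1,\dots,a_4,a_5\rangle$ and $P'=\langle a_1,\dots,a_4,a_6\rangle$. Then $H(P)\cap H(P')\neq0$.}

Let $I'$ be the scheme of triples $(X,X',b)$, with $b\in V_0^{\oplus 6}$, such that
$$(X,b_1,\dots,b_4,b_5)\in I,\qquad (X',b_1,\dots,b_4,b_6)\in I .$$
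The map $I'\to V_0^{\oplus6}$ is a fibre product of two base changes of $\pi$. Let $T\subset I'$ be the closed set where
$$(c_1b_1+\dots+c_4b_4)w_0\in X\cap X'\quad\text{for some }0\neq c\in k^4 .$$
We must show that $(X,X',a)\in T$ for $X=PV_0$ and $X'=P'V_0$.

The space
$$B=\{f\in B_X\cap B_{X'}:fw_0\in X\cap X'\}$$
has codimension at most $2(e+5e^2)+8\leq c_0$ in $V_0$. Choose $Y$ as in Lemma \ref{four}, with $y_2,\dots,y_N$ imposing independent conditions on $B$. Then there are $b_i\in V(-Y)$ with $b_i\equiv a_i$ modulo $B$. By Step 1, $(X,X',b)$ is a point of $I'$ at which $I'\to V_0^{\oplus6}$ is \'etale. So it lies in the closure of the preimage of any dense open subset of $V(-Y)^{\oplus6}$.

A general $b'\in V(-Y)^{\oplus6}$ has a relation $\sum_{i\leq4}b'_iv_i=0$ with $v(z)\neq0$. Then
$$\sum_{i\leq4}v_i(z)b'_i\,w_0=\sum_{i\leq 4}b'_i\,(v_i(z)w_0-v_i)\in\langle b'_1,\dots,b'_4\rangle V_0 .$$
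So every point of $I'$ over $b'$ belongs to $T$. Hence $(X,X',b)\in T$. By the definition of $B$, also $(X,X',a)\in T$.

\medskip
\textbf{Step 3:} {\it Construction of $H_z$.}

Since $H(P)$ depends only on $P$, any three entries of a general $a$ form a basis of $P/H(P)$. Fix general $a_1,a_2,a_3$, with span $Q$. For general $w,w'\in V_0$ there is exactly one element of $H(Q+\langle w,w'\rangle)$ in $w+Q$. By Step 2 it does not depend on $w'$; call it $h(w)$.

Thus $h$ is a rational map from $V_0$ to itself. By uniqueness,
$$h(\alpha w+\beta w'+f)=\alpha h(w)+\beta h(w')$$
for general $w,w'\in V_0$, $\alpha,\beta\in k$ and $f\in Q$. So $h$ is a linear projection with kernel $Q$. Its image has codimension $3$ in $V_0$ and contains $H(P)$ for general $P\supset Q$.

For general $a_4$, this image is the span of the spaces $H(\langle a_1,\dots,a_4,w\rangle)$ with $w$ general. This description is symmetric in $a_1,\dots,a_4$. So the image is unchanged when one of $a_1,a_2,a_3$ is replaced by another general element. It is therefore independent of the general triple, and we call it $H_z$.
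\end{proof}

Let $E[\tau]$, with $\tau^2=0$, be the ring of dual numbers, and let $\partial_1,\partial_2$ be a basis of $\operatorname{Der}_k(E)$. We call a subspace of $E[\tau]$ {\em non-degenerate} if it contains four elements $f_i+\tau g_i$ with
$$\det(f_i,\partial_1f_i,\partial_2f_i,g_i)_{1\leq i\leq4}\neq0 .$$
Given a linear map $\nu$ from a subspace of $E$ to $E$, we write $\tilde f=f+\tau\nu(f)$ and $\wt A=\{\tilde f:f\in A\}$.

\begin{prop}\label{double}
Under Assumption \ref{ass}, there are a birational subspace $W\subset V$ with $\dim W\geq\theta r/6$ and a $k$-linear map $\nu:W\to E$ with the following properties. The space $\wt W$ is non-degenerate, and for every $A\subset W$ of codimension $c\leq q_J^2$,
\begin{equation}\label{key}
\dim\wt W^2-\dim\wt A^2\leq(5-\theta)c+1 .
\end{equation}
\end{prop}
\begin{proof}
Consider the variety
$$\mathcal R=\Big\{(a,v)\in V^{\oplus5}\times V^{\oplus5}:\sum a_iv_i=0\Big\}.$$
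For general $z$, let $\Omega_z\subset V(-z)^{\oplus5}$ be a dense open set on which Lemmas \ref{cb} and \ref{linear} hold. The pairs $(a,v)\in\mathcal R$ with $a\in\Omega_z$ form a vector bundle $\mathcal R_z$ over $\Omega_z$. So some irreducible component $\mathcal C$ of $\mathcal R$ contains $\mathcal R_z$ for all $z$ in a dense subset $S_0\subset S$. We claim that
\begin{equation}\label{dz}
d_z(a,v):=\sum\big(v_i(z)a_i+a_i(z)v_i\big)\in H_z\qquad\text{for all }z\in S_0,\ (a,v)\in\mathcal C .
\end{equation}

Neither $\sum a_iv_i$ nor $d_z(a,v)$ changes if $a$ is replaced by $a+Mv$, with $M$ a constant alternating matrix. By Lemma \ref{cb}(1), some $v_i(z)$, say $v_1(z)$, is not identically zero on $\mathcal R_z$. Where $v_1(z)\neq0$, put
$$a'_i=a_i-\frac{a_i(z)}{v_1(z)}v_1\quad(i\geq2),\qquad a_1'=a_1+\sum_{i\geq2}\frac{a_i(z)}{v_1(z)}v_i .$$
Then $a'\in V(-z)^{\oplus5}$, and $a'=a$ on $\mathcal R_z$. So $a'\in\Omega_z$ on a non-empty open subset of $\mathcal C$. There $d_z(a,v)=\sum v_i(z)a_i'\in H_z$, and \eqref{dz} follows.

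As $S_0$ is dense, the tensors $\sum(v_i\otimes a_i+a_i\otimes v_i)$ with $(a,v)\in\mathcal C$ span an $E$-subspace of codimension at least $4$ in $E\otimes_kV$. They are killed by the three maps $\operatorname{id},\partial_1,\partial_2:V\to E$, which are independent over $E$ because $V$ is birational. So there is a fourth linear map $\nu:V\to E$, independent of these, which kills them too. This means that
\begin{equation}\label{lift}
\sum\tilde a_i\tilde v_i=0\quad\text{in }E[\tau],\qquad\text{for all }(a,v)\in\mathcal C .
\end{equation}

The four maps remain independent on $V_0=V(-z)$ for some $z\in S_0$. Indeed, suppose that $\nu$ is a combination of the other three on two distinct hyperplanes. The two combinations coincide, since the intersection of the hyperplanes is birational. Then $\nu$ is such a combination on all of $V$, which is false.

Fix such a $z$ and take $a\in V_0^{\oplus5}$ general. Then $P$ is birational and $\wt P$ is non-degenerate. By \eqref{lift} and Lemma \ref{cb}(2), the relations of $\tilde a$ in $\wt V_0$ have dimension $\sigma-1$. Lemma \ref{rank}, applied in $E[\tau]$, gives $P\subset W\subset V_0$ with
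$$\sigma-1=\sigma(\wt W)\leq\sigma(W).$$
By Lemma \ref{opt}(2) equality holds, and $W$ has codimension at most $1/\theta$ in $V$. In particular $\dim W\geq(\sigma-1)/5\geq\theta r/6$.

Finally, $A$ is birational by Lemma \ref{opt}(3). So
$$\sigma(\wt A)\leq\sigma(A)\leq\sigma-\theta c=\sigma(\wt W)+1-\theta c,$$
which is \eqref{key}.
\end{proof}

\section{Double structures and Frobenius}

In this section $q>1$ denotes a power of $p$. The first lemma does not use Assumption \ref{ass}. Its proof contains a version of the linearity test of \cite{blr}.

\begin{lem}\label{growth}
Let $U\subset E[\tau]$ be a non-degenerate $E^q$-subspace with $U\cap\tau E=0$. Then $\dim_{E^q}U^2\geq\frac54\dim_{E^q}U$.
\end{lem}
\begin{proof}
We may multiply $U$ by a unit. We may also apply an automorphism $f+\tau g\mapsto f+\tau(g-\partial f)$, with $\partial$ a derivation. So we may assume that $U$ contains $1,x,y\in E$, where $x,y$ are local parameters at a point of $S$. By non-degeneracy, $U\not\subset E$.

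Let $\omega:E^*\to\Z^2$ be the valuation given by lowest monomials in $x,y$, and let $G=(\Z/q)^2$. The monomials $x^iy^j$, $0\leq i,j<q$, form a basis of $E$ over $E^q$ whose values are distinct in $G$. By Gaussian elimination, $U$ has a basis $f_\alpha+\tau g_\alpha$, indexed by a set $\Lambda\subset G$, with $\omega(f_\alpha)\equiv\alpha$. We can take $1,x,y$ as the elements with indices $0,e_1,e_2$.

Choose $t\in E$ of least value among the non-zero quotients $g_\alpha/f_\alpha$. Let $c(\alpha)\in k$ be the residue of $g_\alpha/(tf_\alpha)$. Then $c$ is not identically zero, and $c(0)=c(e_1)=c(e_2)=0$.

Call $\gamma\in G$ {\em ambiguous} if $c(\alpha)+c(\beta)$ takes at least two values on the pairs in $\Lambda$ with $\alpha+\beta=\gamma$. Let $n$ be the number of ambiguous elements. The product of two basis elements is $f_\alpha f_\beta(1+\tau tg)$, where $g$ has residue $c(\alpha)+c(\beta)$. Take one product for each element of $\Lambda+\Lambda$, and a second with a different residue for each ambiguous element. Comparing terms of least value shows that these products are independent over $E^q$. Hence
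$$\dim U^2\geq|\Lambda+\Lambda|+n .$$

Suppose that $\dim U^2<\frac54|\Lambda|$. Kneser's theorem (\cite{tv}, Theorem 5.5) says that $|\Lambda+\Lambda|\geq2|\Lambda+H|-|H|$, where $H$ is the stabilizer of $\Lambda+\Lambda$. So $\Lambda$ lies in one coset of $H$. Since $0,e_1,e_2\in\Lambda$, we get $\Lambda+\Lambda=G$. Therefore
$$|\Lambda|>\tfrac45|G|,\qquad n<\tfrac14|G| .$$

Let $\alpha,\alpha+h,\beta,\beta+h\in\Lambda$. As $\frac24+\frac25<1$, there is $\gamma$ such that $\gamma$ and $\gamma+h$ are not ambiguous and $\gamma-\alpha,\gamma-\beta\in\Lambda$. Then
\begin{align*}
c(\alpha+h)+c(\gamma-\alpha)&=c(\beta+h)+c(\gamma-\beta),\\
c(\alpha)+c(\gamma-\alpha)&=c(\beta)+c(\gamma-\beta).
\end{align*}
So $\lambda(h)=c(\alpha+h)-c(\alpha)$ depends only on $h$. Any three translates of $\Lambda$ meet, so $\lambda$ is defined on all of $G$ and is additive. It vanishes at $e_1$ and $e_2$. Hence $c=0$, a contradiction.
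\end{proof}

Now let $W$ be as in Proposition \ref{double}, and set $u(q)=\dim_{E^q}E^qW$. Let $(R,\mm)$ be the local ring at a general point $z\in S$. By generic freeness, $R^qW$ is a direct summand of the $R^q$-module $R$, of rank $u(q)$. So
\begin{equation}\label{jets}
\text{the image of $W$ in $R/\mm^{[q]}$ has dimension }u(q).
\end{equation}

\begin{lem}\label{dense}
For $q\leq q_J$ one has $\delta q^2\leq u(q)\leq q^2$.
\end{lem}
\begin{proof}
The upper bound is $[E:E^q]$. For the lower bound, note that $\Gamma(W)$ meets at most $u(q)$ cosets of $q\Z^2$. It contains $0,e_1,e_2$, because $W$ is birational and $z$ is general.

Let $\Gamma'$ be the part of $\Gamma(W)$ in one coset. The translates $n\Gamma'+(i,j)$, $0\leq i,j<q$, are disjoint and lie in $(n+2q)\Gamma(W)$. So $q^2|n\Gamma'|\leq h^0((n+2q)K)$. Let $n$ tend to infinity through powers of $2$. By Lemma \ref{rows} and \eqref{mu},
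$$|\Gamma'|\leq\frac{K^2}{2q^2}+2\mu+2\leq\frac{3r}{q^2}.$$
Thus $\theta r/6\leq\dim W\leq3r\,u(q)/q^2$.
\end{proof}

\begin{thm}\label{bounded}
For $0<\varepsilon\leq1$ there are constants $r_0$ and $C$, depending only on $\varepsilon$ and $p$, with the following property. If $K^2\leq(4-\varepsilon)p_g$ and $p_g\geq r_0$, then $S$ has a fibration with $KF\leq C$.
\end{thm}
\begin{proof}
We take $C=5m^2$ and derive a contradiction from Assumption \ref{ass}. Let $W$ and $\nu$ be as in Proposition \ref{double}. Since $z$ is general, $\wt W\subset R[\tau]$.

\medskip
\textbf{Step 1:} {\it $E^{q_0}\wt W\cap\tau E=0$.}

Otherwise $\sum g_i^{q_0}\tilde w_i=\tau f$, with $g_i\in E$, $w_i\in W$ and $f\neq0$. We may assume that the $g_i$ lie in $R$ and that $f$ is a unit of $R$. Then $w=\sum g_i(z)^{q_0}w_i\in W$ satisfies
$$\tilde w\equiv\tau f\pmod{\mm^{q_0}R[\tau]}.$$
Put $t=\lfloor q_0/2\rfloor$ and $A=W\cap\mm^t$, and let $c$ be the codimension of $A$ in $W$. Then $c\leq q_J^2$, and $\wt A^2$ lies in the ideal $\mathfrak a=\mm^{2t}\oplus\tau\mm^t$.

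Consider the image of $\wt W^2$ in $R[\tau]/\mathfrak a$. Its projection to $R/\mm^{2t}$ has dimension at least $4c-4t$, by Lemma \ref{rows} applied to the $c$ elements of $\Gamma(W)$ of degree less than $t$. The kernel of this projection contains the image of $\tilde w\wt W$, which has dimension $c$. So \eqref{key} gives
$$5c-4t\leq(5-\theta)c+1,\qquad\text{hence}\qquad\theta c\leq3p^2q_* .$$
On the other hand $t\geq2q_*$, so $\mm^t\subset\mm^{[q_*]}$. By \eqref{jets} and Lemma \ref{dense}, $c\geq\delta q_*^2$. This contradicts the choice of $q_*$.

\medskip
\textbf{Step 2:} {\it Choice of $q$ and of five multipliers.}

Since $(1-\eta)^J<\delta$, Lemma \ref{dense} gives $j<J$ such that $q=q_j$ and $u=u(q)$ satisfy
\begin{equation}\label{stable}
u(qs)\geq(1-\eta)us^2 .
\end{equation}
Put $U=E^q\wt W$. By Step 1, $U\cap\tau E=0$, so $\dim_{E^q}U=u$.

Take $a\in W^{\oplus5}$ general. Since $k$ is infinite and $\wt W$ spans $U$, the tuple $\tilde a$ maximizes $\dim_{E^q}\wt PU$ among all tuples in $U^{\oplus5}$. Also $\wt P$ is non-degenerate. Lemma \ref{rank} over the field $E^q$ gives $\wt P\subset U'\subset U$ with $\sigma(U')=5u-\dim\wt PU$. By Lemma \ref{growth} for $U'$,
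\begin{equation}\label{five}
\dim_{E^q}\wt PU=5(u-\dim U')+\dim U'^2\geq\tfrac54u .
\end{equation}

\medskip
\textbf{Step 3:} {\it The contradiction.}

Let $R_0=R^q$, a regular local ring of dimension $2$ with maximal ideal $\mm_0$. Put $M=R_0\wt W$ and $M'=\wt PM$. Since $z$ is general, these are free direct summands of the $R_0$-module $R[\tau]$. The rank of $M$ is $u$, and that of $M'$ is at least $\frac54u$ by \eqref{five}.

We have $\mm_0^{[s]}R=\mm^{[qs]}$ and $\dim M/\mm_0^{[s]}M=us^2$. By \eqref{jets} and \eqref{stable}, the image of $\wt W$ in $M/\mm_0^{[s]}M$ has codimension at most $\eta us^2$. The same then holds in the quotient $M/\mm_0^{2t}M$, where now $t=\lfloor s/2\rfloor$. Hence the image of $\wt P\wt W$ in
$$M'/\mm_0^{2t}M'\subset R[\tau]/\mm_0^{2t}R[\tau]$$
has codimension at most $5\eta us^2\leq45\eta ut^2$ in the left-hand space.

Define $A\subset W$ by $\wt A=\wt W\cap\mm_0^tM$. Its codimension is at most $ut(t+1)/2\leq q_J^2$, and $\wt A^2\subset\mm_0^{2t}R[\tau]$. So \eqref{key} gives
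$$\tfrac54\,ut(2t+1)-45\eta ut^2\leq(5-\theta)\,u\,\frac{t(t+1)}2+1 .$$
Since $45\eta<\theta/4$, this yields $\theta t^2/4<5t/2+1$, and so $t<14/\theta$. This contradicts $s\geq30/\theta$.
\end{proof}

\section{Pencils and fundamental groups}

To determine the genus we use the relative Noether inequality (cf.\ \cite{yz}). We recall its proof by Xiao's method \cite{x2}, since the general fibre may be singular.

\begin{lem}\label{slope}
If $S$ has a fibration of genus $\gamma$, then $K^2\geq\frac{4(\gamma-1)}{\gamma}(p_g-\gamma)$.
\end{lem}
\begin{proof}
We have $\gamma\geq2$ and may assume $p_g>\gamma$. Choose general fibres $F_1,F_2,\dots$ successively, and put $W_i=H^0(K-F_1-\dots-F_i)$. Let $W_n$ be the last non-zero one. The ranks $r_i$ of the restrictions of $W_i$ to a general fibre are non-increasing, and $\sum_{i=1}^nr_i=p_g-r_0\geq p_g-\gamma$.

Let $M_i$ be the moving part of $W_i$ on a common resolution of the base points, and $d_i=M_iF$. Clifford's theorem for integral curves (\cite{eks}, Appendix) gives $d_i\geq2r_i-2$. The divisors $M_i$ are nef. For $i<j$, both $M_i-M_j-(j-i)F$ and $K-M_j-jF$ are numerically equivalent to effective divisors. So
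$$M_i^2-M_j^2\geq(j-i)(d_i+d_j),\qquad K^2-M_j^2\geq j(2\gamma-2+d_j).$$

Add these inequalities along the last indices $i_1<i_2<\dots$ at which each rank occurs. If $r_0<\gamma$, we get $K^2\geq4(p_g-\gamma)-2n$, and we also have $K^2\geq(2\gamma-2)n$. If $r_0=\gamma$, both bounds hold with $n+i_1$ in place of $n$; for the second, use only the indices $i_1$ and $n$. In either case $4(p_g-\gamma)\leq K^2+K^2/(\gamma-1)$.
\end{proof}

\begin{thm}\label{pencil}
For each $g\geq2$ there is $b=b(g,p)$ such that every minimal surface of general type with $K^2\leq\frac{4g}{g+1}p_g-b$ has a fibration of genus at most $g$.
\end{thm}
\begin{proof}
Let $r_0$ and $C$ be given by Theorem \ref{bounded} for $\varepsilon=1/(g+1)$, and take $b>4\max(r_0,C)$. Then $p_g\geq r_0$, so $S$ has a fibration of genus $\gamma\leq C$. If $\gamma>g$, Lemma \ref{slope} gives $K^2\geq\frac{4g}{g+1}p_g-4C$, a contradiction.
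\end{proof}

\begin{remark}
For $p\neq2$, the double covers of $\pp^1\times\pp^1$ branched on a smooth curve of bidegree $(2g+4,2n)$ show that the coefficient $4g/(g+1)$ cannot be increased. They have $K^2=4g(n-2)$, $p_g=(g+1)(n-1)$ and a fibration of genus $g+1$. For large $n$ the index theorem excludes fibrations of smaller genus.
\end{remark}

\begin{thm}\label{group}
Let $S$ be a minimal surface of general type with $K^2<4\chi$ and $\pi_1(S)$ infinite. Then some connected finite \'etale cover $Y$ of $S$ has a fibration onto a curve $B$ of positive genus which induces an isomorphism $\pi_1(Y)\cong\pi_1(B)$.
\end{thm}
\begin{proof}
A connected \'etale cover $Y$ of degree $n$ is minimal of general type, with $K_Y^2=nK^2$ and $p_g(Y)\geq n\chi-1$. By Theorem \ref{bounded} there is $C$ such that every cover of sufficiently large degree has a fibration with $K_YF\leq C$. Fix such a cover $Y_0\to B_0$, with general fibre $F_0$ and $K_{Y_0}^2>4C^2$.

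Let $Y\to Y_0$ be a further cover, with its fibration $Y\to B$. The image $F'$ of a general fibre $F$ is nef and has canonical degree at most $C$. The index theorem gives $(F'+F_0)^2<1$, so $F'F_0=0$. Hence $Y\to B$ is the Stein factorization of $Y\to B_0$, and $F$ has degree $K_YF/K_{Y_0}F_0$ over its image.

Replace $Y_0$ by a cover on which $K_YF$ is maximal. Then this degree is always $1$. So for every Galois \'etale cover $Y\to Y_0$, the map $B\to B_0$ is Galois with the same group, and $k(Y)=k(Y_0)k(B)$.

Since $Y\to Y_0$ is \'etale, the ramification index of $B\to B_0$ over a point divides the multiplicity of each component of the corresponding fibre of $Y_0$. So the branch points lie in a fixed finite set, and the indices are bounded. Choose a Galois cover $Y_1\to Y_0$, with base curve $B_1$, for which the product of these indices is maximal.

For every Galois \'etale cover $Y\to Y_0$ dominating $Y_1$, the map $B\to B_1$ is then \'etale and $Y=Y_1\times_{B_1}B$. Thus the surjection $\pi_1(Y_1)\to\pi_1(B_1)$ is an isomorphism. The group is infinite, so $B_1$ has positive genus.
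\end{proof}

\begin{remark}
In Theorem \ref{group}, $Y$ and $B$ have the same first Betti number, so the Albanese image of $Y$ is a curve. This recovers the Severi inequality in positive characteristic. More generally, $K^2\geq4\chi$ holds whenever $\pi_1(S)$ has no open subgroup isomorphic to the fundamental group of a smooth projective curve.
\end{remark}

\end{document}
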